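\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{pro}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{re}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\g}{\widehat{\mathfrak g}}
\newcommand{\sW}{\mathscr W}
\newcommand{\bW}{\overline{\mathscr W}}
\newcommand{\sP}{\mathscr P}
\newcommand{\sG}{\mathscr G}
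\newcommand{\sD}{\mathscr D}
\newcommand{\OO}{\mathscr O}
\newcommand{\sH}{\mathsf H}
\newcommand{\LL}{\mathbb L}
\newcommand{\BB}{\mathbb B}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Adm}{\mathrm{Pr}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The Gelfand--Fuks theorem for admissible W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sW$ be the universal affine W-algebra of a simple Lie algebra, an arbitrary nilpotent element and an admissible level. We compute all higher extensions over $\sW$ between positive energy modules of its admissible quotient. They are obtained from the extensions over the quotient by tensoring with the cohomology ring of the loop group. In particular, the Yoneda algebra of every minimal series module is the cohomology ring of the loop group, and distinct minimal series modules have no extensions in any degree.
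\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Gelfand and Fuks \cite{GF} showed that the cohomology of the Lie algebra of vector fields on the circle is freely generated by classes of degrees two and three. It is therefore the cohomology ring of the free loop space of $SU(2)$. One can read their theorem as a computation of the self-extensions of the trivial Virasoro module, which is the first member of the minimal series. It is natural to ask what the corresponding statement is for the minimal series of other W-algebras, and why a loop group should enter.

\subsection{} Affine W-algebras arise from affine Lie algebras by Drinfeld--Sokolov reduction \cite{FF,KRW}. Frenkel--Kac--Wakimoto \cite{FKW} predicted that the reduction carries the admissible modules of Kac--Wakimoto \cite{KW89} to the minimal series. Arakawa \cite{A07} proved this for the minus reduction. Dhillon \cite{Dh} proved it for the plus reduction and its spectral flows, by following admissible modules through the intertwining functors of the loop group.

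These results identify the minimal series as objects of the derived category of W-algebra modules. Our subject is the morphisms between them.

\subsection{} Extensions of degree one are well understood. Gorelik--Kac \cite{GK} proved complete reducibility for admissible modules. The rationality of the minimal models is due to Arakawa \cite{A15b} for principal nilpotents, and to Arakawa--van Ekeren \cite{AvE} and McRae \cite{McR} for the other exceptional W-algebras.

The computations in higher degrees known to us concern Lie algebras. For the Virasoro algebra there is the work of Feigin--Fuchs \cite{FFu}, the program of Feigin \cite{Fe} on vector fields with minimal model coefficients, and the calculation of extensions in Category $\OO$ by Boe--Nakano--Wiesner \cite{BNW}. For affine Lie algebras there are the theorems of Kumar \cite{Ku} and Teleman \cite{Te} at integrable levels, and of Frenkel--Teleman \cite{FT} at the critical level.

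The general case lacks the tools used there. A W-algebra has nonlinear commutation relations, so it has no Chevalley complex, and usually no trivial module. For a distinguished nilpotent that is not principal, there are no Verma modules of the usual kind from which to build resolutions. Finally, at a fractional level the loop group does not act on the modules.

\subsection{} In this paper we determine the higher extensions, together with their products, for every simple Lie algebra, every nilpotent element and every admissible level.

\section{Statement of results}\label{s:results}

\subsection{} Let $\fg$ be a complex simple Lie algebra with exponents $e_1,\dots,e_r$, and let $K$ be the corresponding simply connected compact group. The cohomology of its free loop group is
\[
\sH:=H^*(LK,\C)=\C[\omega_1,\dots,\omega_r]\otimes\Lambda(\theta_1,\dots,\theta_r),\qquad \deg\omega_i=2e_i,\quad \deg\theta_i=2e_i+1 .
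\]

Fix a nilpotent element $f\in\fg$ and an admissible level $k=-h^\vee+p/q$. Write $V^k$ and $V_k$ for the universal and the simple affine vertex algebras, and denote their Drinfeld--Sokolov reductions by
\[
\sW=H^0_f(V^k),\qquad \bW=H^0_f(V_k).
\]
By \cite{A15a}, $\bW$ is a quotient of $\sW$, and it is nonzero exactly when $f$ lies in the closure of a certain nilpotent orbit $\mathbb O_q$. It then surjects onto the simple quotient $\sW_k(\fg,f)$. For $f\in\mathbb O_q$ the algebra $\sW_k(\fg,f)$ is called \emph{exceptional}. The exceptional algebras with $f$ principal are the minimal models of \cite{FKW}.

\subsection{}\label{ss:pos} We give $\sW$ the conformal weights $\Delta$ coming from the Dynkin grading. A \emph{positive energy module} is a module $M=\bigoplus_{n\in\Z_{\geq0}}M_n$ on which homogeneous vectors act by fields
\[
a(z)=\sum_{n\in\Z}a_nz^{-n-\Delta(a)},\qquad a_nM_m\subset M_{m-n}.
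\]
For even $f$, and in particular for principal $f$, these are ordinary untwisted modules. In general they are Ramond twisted. The grading is part of the data, morphisms preserve it, and the $M_n$ may be infinite dimensional. We write $\sP(\sW)$ for this abelian category and $\Ext_\sW$ for its Ext groups, and similarly for $\bW$.

\subsection{} Our main result is the following.

\begin{theo}\label{t:main}
The algebra $\sH$ acts on the groups $\Ext^*_\sW(M,N)$, for $M,N\in\sP(\sW)$, and the Yoneda product is $\sH$-bilinear in the graded sense. For all $M,N\in\sP(\bW)$, the resulting map
\[
\sH\otimes\Ext^*_{\bW}(M,N)\longrightarrow\Ext^*_\sW(M,N)
\]
is an isomorphism.
\end{theo}

The left-hand side is governed by the finite W-algebra. Indeed, the proof identifies $\sP(\bW)$ with a product of copies of the category of $\Zhu(\bW)$-modules, one for each shift of the grading. For exceptional algebras the answer becomes explicit.

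\begin{cor}\label{c:main}
Let $f\in\mathbb O_q$, and let $L,L'$ be simple positive energy $\sW_k(\fg,f)$-modules. Then
\[
\Ext^*_\sW(L,L')\simeq\begin{cases}H^*(LK,\C)&\text{if }L\simeq L',\\0&\text{otherwise,}\end{cases}
\]
and for $L=L'$ this is an isomorphism of graded algebras.
\end{cor}

Thus the Yoneda algebra is independent of the module, the level and the nilpotent.

\begin{ex}
For $\fg=\mathfrak{sl}_2$, $f$ principal and $(p,q)=(2,3)$, the module $L$ is the trivial Virasoro module, and we find the algebra of Gelfand and Fuks. For any minimal series module of the algebra $\sW_3$, the self-extensions have Poincar\'e series $(1+u^3)(1+u^5)/((1-u^2)(1-u^4))$. For $f=0$, Theorem \ref{t:main} computes the extensions over the affine Lie algebra between arbitrary positive energy $V_k$-modules, such as relaxed highest weight modules.
\end{ex}

\begin{re}
We work throughout in the category of Section \ref{ss:pos}. We make no assertion about modules that are not of positive energy, about the untwisted sector when $f$ is not even, or about curves of higher genus.
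\end{re}

\subsection{} The proof has three steps. The algebra $\sH$ is the cohomology of the loop algebra, so it acts by cup product on extensions between modules for the affine Lie algebra.

We first treat admissible highest weight modules. A resolution by Verma modules gives the size of the Ext algebra, so the point is that the action is faithful. Here we use the mechanism of \cite{Dh}: the intertwining functor of a simple reflection either moves an admissible module to another one, or preserves it up to a shift. This makes the annihilator in the cohomology of the affine flag variety invariant under the integral Weyl group. Invariance under a lattice of translations then forces it to vanish.

Second, we consider the universal admissible module, whose lowest component is the Zhu algebra of $V_k$. Its self-extensions are Harish-Chandra bimodules, so they can be computed by testing against highest weight modules. This gives the theorem for $f=0$.

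Third, we show that reduction identifies $\sP(\sW)$, with all its Ext groups, with a category of Whittaker modules for the affine Lie algebra. This step is modelled on Raskin's affine Skryabin theorem for principal $f$ \cite{Ra} (see also \cite{DR}), and on Arakawa's computation of the reductions of Verma and dual Verma modules \cite{A07,A11}.

\subsection{} Section \ref{s:prelim} collects the results we quote. The three steps occupy Sections \ref{s:hw}, \ref{s:all} and \ref{s:red}.

\section{Notation and preliminaries}\label{s:prelim}

\subsection{Graded modules}\label{ss:graded} Put $U=U(\fg)$, $\fl=\fg[t,t^{-1}]$ and $\fu=t^{-1}\fg[t^{-1}]$, and let $\g$ be the affine central extension of $\fl$. Let $\sG$ be the category of all $\Z$-graded $\g$-modules of level $k$, where $xt^n$ has degree $-n$. We set $M\sh s_n=M_{n-s}$. Let $\sP\subset\sG$ consist of the modules in degrees $\geq0$. The notations $\sP^{\geq b}$ and $\sP^{>b}$ have the evident meaning, also for $\sW$.

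A $\fg$-module $X$ gives objects $\Ind X$ and $\Coind X$ of $\sP$, induced from $\fg[t]$ and coinduced from $\fg[t^{-1}]$. We will use the following repeatedly.
\begin{itemize}
\item[(D)] For $N\in\sP^{\geq b}$, the canonical maps $\Ind(N_b)\sh b\to N$ and $N\to\Coind(N_b)\sh b$ have kernels and cokernels in $\sP^{>b}$.
\end{itemize}
Shapiro's lemma gives
\begin{align}
\Ext^*_\sG(\Ind X\sh a,\Coind X'\sh b)&=\delta_{ab}\Ext^*_\fg(X,X'),\label{e:ic}\\
\Ext^*_\sG(\Ind X\sh a,N)&=0\qquad\text{for }N\in\sP^{>a}.\label{e:high}
\end{align}
For \eqref{e:high}, note that the relevant cochains of $\fg[t]$ take values in degrees $\leq a$.

For $j\geq0$, take the quotient of $(U(\fg[t])\otimes_UX)\sh j$ by its components of negative degree and induce it to $\g$. The result $P_j(X)\in\sP$ satisfies $\Hom(P_j(X),N)=\Hom_\fg(X,N_j)$ for $N\in\sP$. It has a finite filtration with subquotients $\Ind(V\otimes X)\sh a$, where $V$ is finite dimensional and $0\leq a\leq j$. The term with $a=0$ is a submodule.

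\subsection{Admissible modules} Fix a Borel subalgebra $\fh\oplus\fn_+$ of $\fg$. Let $M(\lambda)$ and $L(\lambda)$ be the Verma and simple $\fg$-modules, and let $\LL_\lambda\in\sP$ be the simple module with $L(\lambda)$ in degree zero. The extended affine Weyl group $\widetilde W$ acts on $\fh^*$ by the level $k$ dot action, and $W_\lambda\subset\widetilde W$ denotes the integral Weyl group.

Let $\Adm$ be the set of $\lambda$ for which $\lambda+k\Lambda_0$ is regular dominant, with integral roots $\widetilde W$-conjugate to those of $k\Lambda_0$. Such $\lambda$ are also regular dominant for $\fg$. We use three facts.
\begin{itemize}
\item[(A1)] For $\lambda\in\Adm$, the Coxeter system $W_\lambda$ is isomorphic to the affine Weyl group of $\fg$ or of its Langlands dual. The orbit $\widetilde W\cdot\lambda$ contains a weight $\lambda_0\in\Adm$ that is dominant integral for $\fg$, and $W_{\lambda_0}$ contains the translations by $q$ times the coroot lattice \cite{KW89}, \cite[Section 2]{AvE}.
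\item[(A2)] For $\lambda\in\Adm$, the module $\LL_\lambda$ has a resolution whose $i$th term is the sum of the affine Verma modules of highest weights $w\cdot(\lambda+k\Lambda_0)$, for $w$ of length $i$ in $W_\lambda$. This follows from Fiebig's equivalence \cite{Fi}; see \cite{A14}.
\item[(A3)] The algebra $A:=\Zhu(V_k)=U/I$ is the product of the distinct simple algebras $A_\lambda=U/\operatorname{Ann}L(\lambda)$, $\lambda\in\Adm$. Every $A$-module in Category $\OO$ is a direct sum of modules $L(\lambda)$ with $\lambda\in\Adm$ \cite{A16}, \cite[Section 3]{AvE}.
\end{itemize}

By a \emph{Harish-Chandra bimodule} we mean a finitely generated $U$-bimodule with locally finite adjoint action. Let $\lambda$ be regular dominant. The theorem of Bernstein--Gelfand \cite{BG} says that $B\mapsto B\otimes_UM(\lambda)$ is an equivalence from the Harish-Chandra bimodules having the central character of $M(\lambda)$ on the right to the modules in $\OO$ whose weights differ from $\lambda$ by integral weights.

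\subsection{Cohomology of the loop algebra}\label{ss:coh} The groups $\Ext^*_\sG(M,N)$ are computed by the Chevalley complex $C^*(M,N)$ of degree preserving maps $\Lambda^*\fl\otimes M\to N$. The algebra $\Ext^*(\C,\C)$ formed at level zero acts on them by cup product, and composition is bilinear for this action.

A \emph{weight module} is a level $k$ module for $\g\rtimes\C t\partial_t$ on which $\fh\oplus\C t\partial_t$ acts semisimply. We write $\Ext_\wt$ for extensions in this category. They are computed by the maps $\Lambda^*(\fl/\fh)\otimes M\to N$ that preserve weights, and the corresponding cohomology $\sH_\wt$ with trivial coefficients acts on them in the same way.

Let $T\subset K$ be a maximal torus. By Kumar's theorem \cite{Ku}, integration of invariant forms gives an algebra isomorphism
\begin{equation}\label{e:kumar}
\sH_\wt\simeq H^*(LK/T)=H^*(\Omega K)\otimes H^*(K/T),
\end{equation}
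under which $H^*(\Omega K)=\C[\omega_1,\dots,\omega_r]$ is the cohomology relative to $\fg$. Elements of $\widetilde W$ lift to automorphisms of $\g\rtimes\C t\partial_t$ preserving the Cartan subalgebra, so they act on $\sH_\wt$. For the affine Weyl group this action is induced by right multiplication on $LK/T$.

Suppose $\fh$ acts semisimply on $M,N\in\sG$. As $\fh$ acts trivially on cohomology, only the cochains of $\fh$-weight zero contribute, and the Hochschild--Serre spectral sequence reads
\begin{equation}\label{e:HS}
\Ext^*_\wt(M,N)\otimes\Lambda^*\fh^*\Longrightarrow\Ext^*_\sG(M,N).
\end{equation}
For trivial coefficients, the weight zero cochains form the Koszul complex on the Chern classes of $LK\to LK/T$. This gives the standard identification $\Ext^*(\C,\C)=\sH$, which we use from now on.

\subsection{Whittaker modules}\label{ss:wh} Let $\fg=\bigoplus_{j\in\frac12\Z}\fg_j$ be the Dynkin grading, with $f\in\fg_{-1}$. Put $\chi=(f|\cdot)$ and $\fn=\fg_{>0}$. Let $\fm$ be the sum of $\fg_{\geq1}$ and a Lagrangian subspace of $\fg_{1/2}$.

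A $\fg$-module is \emph{Whittaker} if $x+\chi(x)$ acts locally nilpotently for $x\in\fm$. This class is stable under subquotients, direct sums and tensor products with finite dimensional modules. Put $Q=U\otimes_{U(\fm)}\C_{-\chi}$, and let $Z=\End(Q)^{\mathrm{op}}$ be the finite W-algebra. We need two facts.
\begin{itemize}
\item[(W1)] The functor $\Wh=\Hom_\fg(Q,-)$ is an equivalence from Whittaker modules to $Z$-modules. For Whittaker $X$ one has $\Ext^i_\fg(Q,X)=H^i(\fm,X\otimes\C_\chi)=0$ for $i>0$ \cite{Sk,GG}.
\item[(W2)] For a Harish-Chandra bimodule $B$ one has $\Tor_i^U(B,Q)=0$ for $i>0$ \cite{Gi}.
\end{itemize}
Let $\sP_{\Wh}\subset\sP$ consist of the modules that are Whittaker over $\fg$. For $f=0$ it is all of $\sP$.

\subsection{The BRST complex}\label{ss:brst} The algebra $\sW$ is the cohomology of a differential $d$ on $V^k\otimes F$. The ghost algebra $F$ has odd generators $\varphi_u,\varphi^u$, indexed by a homogeneous basis of $\fn$, and even generators $\Phi_u$ for $u\in\fg_{1/2}$. For $x,u\in\fg_j$, the conformal weights of $x,\varphi_u,\varphi^u,\Phi_u$ are $1-j,1-j,j,\frac12$. Let $J^x$ be the usual sum of $x$ and a bilinear expression in the odd ghosts.
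\begin{itemize}
\item[(B1)] \cite[Section 4]{KW04} Let $C^+$ be the subalgebra generated by the $\varphi_u$ and $d\varphi_u$; here $d\varphi_u-u\in F$. Let $C^-$ be generated by the $J^x$ for $x\in\fg_{\leq0}$, the $\Phi_u$ and the $\varphi^u$. Both are stable under $d$. In each case the modes of the generators and the scalars span a Lie superalgebra. Modulo products and derivatives, $d$ acts on the generators of $C^-$ by the surjection
\[
\operatorname{ad}f:\fg_{\leq1/2}\longrightarrow\fg_{<0}\simeq\fn^*,
\]
whose kernel is $\fg^f$. The algebra $\sW$ is freely generated by homogeneous cocycles $W^x\in C^-$, indexed by a basis of $\fg^f$, with $W^x=J^x$ modulo products and derivatives.
\item[(B2)] \cite{DK,GG}, \cite[Sections 3 and 8]{A15b} Let $\sD=U(\fn)/(x-\chi(x):x\in\fg_{\geq1})$, and let $Cl$ be the Clifford algebra of $\fn\oplus\fn^*$. Then $\Zhu(V^k\otimes F)=U\otimes\sD\otimes Cl$. Its cohomology is $\Zhu(\sW)$, and the natural projections
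\[
\Zhu(\sW)\to\big((U\otimes\sD)/(U\otimes\sD)\fn\big)^\fn=(U\otimes_{U(\fg_{\geq1})}\C_{-\chi})^\fn\to Z
\]
are isomorphisms. They identify $\Zhu(\bW)$ with the quotient $\Wh(Q/IQ)$ of $Z$.
\end{itemize}
In particular, a Whittaker module $X$ is killed by $I$ if and only if $\Wh(X)$ is a $\Zhu(\bW)$-module. Indeed, both conditions say that $X$ is a quotient of a sum of copies of $Q/IQ$.

\section{Intertwining functors and highest weight modules}\label{s:hw}

\subsection{} The goal of this section is the following.

\begin{theo}\label{t:hw}
Let $\lambda,\mu\in\Adm$. Then $\Ext^*_\sG(\LL_\mu\sh a,\LL_\lambda\sh b)=0$ unless $\mu=\lambda$ and $a=b$. Moreover, the action on the identity gives an isomorphism $\sH\to\Ext^*_\sG(\LL_\lambda,\LL_\lambda)$.
\end{theo}

By \eqref{e:HS}, it suffices to prove the same statements for $\Ext_\wt$ and $\sH_\wt$.

\subsection{} We begin by comparing dimensions.

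\begin{lemma}\label{l:size}
The group $\Ext^*_\wt(\LL_\mu\sh a,\LL_\lambda\sh b)$ vanishes unless $\mu=\lambda$ and $a=b$. In that case it has the same graded dimension as $\sH_\wt$.
\end{lemma}

\begin{proof}
Resolve the first module as in (A2), and the second by the contragredient of such a resolution. Between a Verma module and a dual Verma module, $\Ext^*_\wt$ is $\C$ in degree zero if the highest weights agree, and vanishes otherwise. The orbits of distinct regular dominant weights under their integral Weyl groups are disjoint, which gives the vanishing.

In the remaining case the Poincar\'e series is $\sum_{w\in W_\lambda}u^{2\ell(w)}$, with lengths taken in $W_\lambda$. By (A1) and Bott's formula it depends only on the exponents of $\fg$, and it equals the Poincar\'e series of $LK/T$.
\end{proof}

It remains to show that the ideal
\[
\fa_\lambda=\ker\big(\sH_\wt\to\Ext^*_\wt(\LL_\lambda,\LL_\lambda)\big)
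\]
is zero. Note that it does not change if we shift the action of $t\partial_t$ by a constant.

\subsection{} We next see how $\widetilde W$ moves these ideals. We realize the intertwining functor of a simple reflection by Ore localization, as in \cite{Ark,Ma}.

\begin{pro}\label{p:twist}
Let $\lambda\in\Adm$ and $w\in\widetilde W$. Then $w\fa_\lambda=\fa_\mu$, where $\mu\in\Adm$ is the unique dominant weight in $wW_\lambda\cdot\lambda$. In particular, $\fa_\lambda$ is stable under $W_\lambda$.
\end{pro}

\begin{proof}
The assertion is compatible with products in $\widetilde W$, so we check it on generators. Twisting a module by a lift of $w$ transforms the annihilator of its identity by $w$. This settles the elements of length zero. It also settles $w=s_\alpha$ for a simple root $\alpha$ that is integral for $\lambda$. In that case $\LL_\lambda$ is integrable for the corresponding $\mathfrak{sl}_2$, and so is isomorphic to its twist.

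Now let $\alpha$ be a simple root that is not integral for $\lambda$, and let $y$ be a root vector of weight $-\alpha$. Then $y$ acts injectively on $L=\LL_\lambda$. Inverting it gives an exact sequence of weight modules
\begin{equation}\label{e:ore}
0\to L\to L_y\to L'\to0 .
\end{equation}

We first identify $L'$. Write the affine Weyl denominator as $(1-e^{-\alpha})R$, where $R$ is $s_\alpha$-invariant. By (A2),
\[
\ch L=\frac{\xi}{1-e^{-\alpha}},\qquad \xi=R^{-1}\sum_{v\in W_\lambda}(-1)^{\ell(v)}e^{v\cdot(\lambda+k\Lambda_0)},
\]
and $\xi$ has finite support on each line parallel to $\alpha$. Hence $\ch L'=\xi\sum_{m\geq1}e^{m\alpha}$. Applying $s_\alpha$ gives $\ch\LL_{s_\alpha\cdot\lambda}$, up to a shift of the grading. So the twist of $L'$ by $s_\alpha$ is $\LL_{s_\alpha\cdot\lambda}$.

It remains to see that the identities of $L$ and $L'$ have the same annihilator. We claim that
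\[
\Ext^*_\wt(L',L_y)=0\qquad\text{and}\qquad\Ext^*_\wt(L_y,L)=0 .
\]
The first equality holds because localization is an exact left adjoint of the forgetful functor, and kills $L'$. For the second, let $F_\nu$ be the projective weight module freely generated by a vector of weight $\nu$. Then $L_y$ has a resolution by sums of modules $(F_\nu)_y=\varinjlim_nF_{\nu+n\alpha}$. The complex $R\Hom((F_\nu)_y,L)$ is the derived inverse limit of the weight spaces $L_{\nu+n\alpha}$, and these vanish for large $n$.

By the claim, composition with the class $\delta$ of \eqref{e:ore} gives isomorphisms
\[
\Ext^*_\wt(L',L')\xrightarrow{\ \sim\ }\Ext^{*+1}_\wt(L',L)\xleftarrow{\ \sim\ }\Ext^*_\wt(L,L).
\]
They are $\sH_\wt$-linear and send both identities to $\delta$. So both annihilators equal that of $\delta$.
\end{proof}

\subsection{} Invariance under translations is very restrictive.

\begin{lemma}\label{l:ideal}
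Let $\fa\subset H^*(\Omega K)$ be a proper graded ideal. If $\fa\otimes H^*(K/T)$ is stable under a finite index subgroup of the translations, then $\fa=0$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_r$ be basic invariant polynomials. The clutching construction gives a $K$-bundle on $S^2\times\Omega K$. We may take $\omega_i$ to be the integral over $S^2$ of its characteristic class $p_i$. These classes are primitive for the group structure of $\Omega K$; cf.\ \cite{Bo}.

For a cocharacter $\gamma$ of $T$, right multiplication by $t^\gamma$ acts on $LK/T=\Omega K\times K/T$ by
\[
(\ell,gT)\longmapsto(\ell\cdot gt^\gamma g^{-1},\,gT).
\]
The pullback of the bundle along $gT\mapsto gt^\gamma g^{-1}$ reduces to $T$. Its Chern class is $c+\gamma\sigma$, where $c$ is the Chern class of $K\to K/T$ and $\sigma$ generates $H^2(S^2)$. Therefore the translation fixes $H^*(K/T)$ and sends
\[
\omega_i\longmapsto\omega_i+\partial_\gamma p_i,
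\]
where $\partial_\gamma p_i$ is viewed in the coinvariant algebra $H^*(K/T)$.

Let $x\in\fa$, and let $\gamma$ lie in the given subgroup. The translate of $x$ by $n\gamma$ is a polynomial in $n$ with values in $\fa\otimes H^*(K/T)$. Its linear term gives
\[
\sum_i\frac{\partial x}{\partial\omega_i}\otimes\partial_\gamma p_i\in\fa\otimes H^*(K/T).
\]
By linearity this holds for all $\gamma\in\fh$. The $r$ linear maps $\gamma\mapsto\partial_\gamma p_i$ from $\fh$ to $H^*(K/T)$ are linearly independent, since the Jacobian of the $p_i$ is nonzero in the coinvariant algebra. Hence $\fa$ is stable under every $\partial/\partial\omega_i$. A proper ideal with this property is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hw}]
By Lemma \ref{l:size} we must show $\fa_\lambda=0$. By Proposition \ref{p:twist} and (A1), we may assume that $\lambda$ is dominant integral for $\fg$.

The graded components of $\LL_\lambda$ are then finite dimensional, so the spaces of cochains are products of finite dimensional $\fg$-modules. Let $E$ be the cohomology of the subcomplex of $C^*(\LL_\lambda,\LL_\lambda)$ of cochains relative to $\fg$. The Hochschild--Serre spectral sequence of $\fh\subset\fg\subset\fl$ has second page $E\otimes H^*(\fg,\fh)$. It degenerates, because $H^*(\fg,\fh)=H^*(K/T)$ lifts to $\sH_\wt$ by \eqref{e:kumar}. So cup product gives
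\[
\Ext^*_\wt(\LL_\lambda,\LL_\lambda)=E\otimes H^*(K/T).
\]
Thus $\fa_\lambda=\fa\otimes H^*(K/T)$, where $\fa$ is the kernel of $H^*(\Omega K)\to E$. By Proposition \ref{p:twist} and (A1), Lemma \ref{l:ideal} applies and gives $\fa=0$.
\end{proof}

\section{The universal admissible module}\label{s:all}

In this section we pass from highest weight modules to all positive energy $V_k$-modules.

\subsection{} We first check that it does not matter in which category we compute extensions.

\begin{lemma}\label{l:same}
The $P_j(Q)$ are projective generators of $\sP_{\Wh}$, and the inclusion $\sP_{\Wh}\to\sG$ induces isomorphisms on all Ext groups. In particular, this holds for the $P_j(U)$ and $\sP\to\sG$.
\end{lemma}

\begin{proof}
The first assertion follows from (W1). For the second, it suffices to show that $\Ext^{>0}_\sG(P,N)=0$ for $P=P_j(Q)$ and $N\in\sP_{\Wh}$.

By \eqref{e:high} this holds for $N\in\sP^{>j}$. By \eqref{e:ic} it holds for shifts of $\Coind X$ with $X$ Whittaker, because $\Ext^{>0}_\fg(V\otimes Q,X)=0$ by (W1). As $\Hom(P,-)$ is exact on $\sP_{\Wh}$, if it holds for two terms of a short exact sequence in $\sP_{\Wh}$ then it holds for the third. Now use (D) and descending induction on the lowest degree of $N$.
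\end{proof}

\subsection{} We need two properties of the algebra $A$.

\begin{lemma}\label{l:ss}
Every Harish-Chandra bimodule $B$ with $BI=0$ is semisimple, and is projective as a right $A$-module.
\end{lemma}

\begin{proof}
Such a bimodule is a quotient of a finite sum of bimodules $V\otimes A_\lambda$ with $V$ finite dimensional. So it suffices to show that these are semisimple. As $A_\lambda$ is a simple bimodule, $A_\lambda\otimes_UM(\lambda)=L(\lambda)$. By the Bernstein--Gelfand equivalence, we must therefore show that $V\otimes L(\lambda)$ is semisimple.

For $\nu$ differing from $\lambda$ by an integral weight, put $a_\nu=\sum_w\det(w)\ch M(w\cdot\nu)$, where $w$ runs over the finite integral Weyl group of $\lambda$. Then $a_\nu=\ch L(\nu)$ for regular dominant $\nu$. Every $a_\nu$ is zero or, up to sign, of this form. Since
\[
\ch(V\otimes L(\lambda))=\sum_\beta\dim V_\beta\cdot a_{\lambda+\beta},
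\]
all composition factors have dominant highest weights. Such simple modules have no extensions in $\OO$, because a dominant Verma module is projective and its radical has no dominant composition factor.
\end{proof}

\begin{lemma}\label{l:rigid}
For $\lambda,\mu\in\Adm$ one has $\Ext^{>0}_A(L(\mu),L(\lambda))=0$.
\end{lemma}

\begin{proof}
We may assume that $A_\lambda=A_\mu$. Let $U_\mu$ be the central reduction of $U$ acting on $M(\mu)$. The bimodule $A_\mu$ has a resolution by bimodules $V\otimes U_\mu$. So the exactness of the Bernstein--Gelfand functor gives $A_\mu\otimes^L_{U_\mu}M(\mu)=L(\mu)$, and hence
\[
\Ext^*_A(L(\mu),L(\lambda))=\Ext^*_{U_\mu}(M(\mu),L(\lambda)).
\]
By a theorem of Kostant, $U_\mu$ is free over $U(\fn_+)$. As $\mu$ is regular, $U_\mu/U_\mu\fn_+$ is the direct sum of the $M(w\cdot\mu)$ over the finite Weyl group. Thus the right-hand side is
\[
H^*(\fn_+,L(\lambda))_\mu=\Ext^*_\OO(M(\mu),L(\lambda)).
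\]
This vanishes in positive degrees because $M(\mu)$ is projective in $\OO$.
\end{proof}

\subsection{} For an $A$-module $X$, let $\LL(X)$ be the image of $\Ind X\to\Coind X$. It is a quotient of every object of $\sP$ generated by a degree zero component $X$. So it is a $V_k$-module, by Zhu's theory. Also $\LL(L(\lambda))=\LL_\lambda$. The \emph{universal admissible module} is
\[
\BB=\LL(A),
\]
with its right action of $A$.

By Lemma \ref{l:ss}, the kernel and image of $\Ind A\to\Coind A$ are direct summands as right $A$-modules. Hence $\BB$ is projective over $A$, and $\LL(X)=\BB\otimes_AX$. In particular $\LL$ is exact.

Put $P_j=P_j(U)$. For a finite dimensional $\fg$-module $V$, let $\g$ act on $P_j\otimes V$ through the first factor, and let $\fg$ act on the right by $(u\otimes v)x=ux\otimes v-u\otimes xv$.

\begin{lemma}\label{l:fin}
For $a\geq0$, the module $\BB\sh a$ has a resolution, compatible with the right action of $\fg$, in which each term is a finite sum of modules $P_j\otimes V$.
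\end{lemma}

\begin{proof}
Consider the objects $M\in\sP$ with a commuting right $\fg$-action such that each $M_n$ is a Harish-Chandra bimodule and each $H_i(\fu,M)$ lies in finitely many degrees.

The module $\BB\sh a$ is of this kind. Indeed, the exact and faithful functor $-\otimes_UM(\lambda)$ carries $H_i(\fu,\LL(A_\lambda))$ to $H_i(\fu,\LL_\lambda)$, which lies in finitely many degrees by (A2). The modules $P_j\otimes V$ are also of this kind, being free over $U(\fu)$ on generators of degree at most $j$.

Any such $M$ is generated by finitely many finite dimensional $\operatorname{ad}$-stable subspaces $V\subset M_j$, by the condition on $H_0$. So it is a quotient of a finite sum of modules $P_j\otimes V$. The kernel is again of the same kind, by the long exact sequence in homology, and we iterate.
\end{proof}

\subsection{} We can now extend Theorem \ref{t:hw}.

\begin{theo}\label{t:aff}
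For all $A$-modules $X,Y$, the natural map
\[
\sH\otimes\Ext^*_A(Y,X)\longrightarrow\Ext^*_\sG(\LL(Y),\LL(X))
\]
is an isomorphism. Moreover, $\Ext^*_\sG(\LL(Y)\sh a,\LL(X)\sh b)=0$ for $a\neq b$.
\end{theo}

\begin{proof}
Fix $a,b\geq0$, and consider the left $A$-modules
\[
E^i(X)=\Ext^i_\sG(\BB\sh a,\LL(X)\sh b).
\]
An element of $X$ defines a map $\BB\to\LL(X)$. So the action of $\sH$ gives natural $A$-linear maps
\[
\eta_X:\delta_{ab}\,\sH^i\otimes X\to E^i(X).
\]
We first show that these are isomorphisms.

By Lemma \ref{l:same}, we may compute $E^*(A)$ with the resolution of Lemma \ref{l:fin}. The terms of the resulting complex are finite sums of spaces $V^*\otimes\BB_{j-b}$. These are Harish-Chandra bimodules killed on the right by $I$. By Lemma \ref{l:ss}, the complex is the direct sum of its cohomology and a contractible complex. Tensoring it with $X$ gives the complex computing $E^*(X)$. We conclude that $E^i(A)$ is a Harish-Chandra bimodule, and that
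\[
E^i(X)=E^i(A)\otimes_AX,\qquad\eta_X=\eta_A\otimes_AX .
\]
By the Bernstein--Gelfand equivalence, it therefore suffices to treat $X=L(\lambda)$ with $\lambda\in\Adm$.

In this case $E^i(X)$ lies in $\OO$, so by (A3) it is a direct sum of modules $L(\mu)$ with $\mu\in\Adm$. Applying the exact functor $\LL$ to a free resolution of $L(\mu)$ gives a spectral sequence
\[
\Ext^j_A(L(\mu),E^i(X))\Longrightarrow\Ext^{i+j}_\sG(\LL_\mu\sh a,\LL_\lambda\sh b).
\]
By Lemma \ref{l:rigid}, its edge map
\[
\Ext^i_\sG(\LL_\mu\sh a,\LL_\lambda\sh b)\to\Hom_A(L(\mu),E^i(X))
\]
is an isomorphism. For $\mu=\lambda$ and $a=b$, it sends $h\cdot\mathrm{id}$ to $\eta_X(h\otimes-)$. Theorem \ref{t:hw} now shows that $\eta_X$ is an isomorphism.

For general $Y$, let $F_\bullet\to Y$ be a free resolution. The groups in the theorem are computed by
\[
\Hom_A\big(F_\bullet,\,C^*(\BB\sh a,\LL(X)\sh b)\big).
\]
Choose cocycles representing a basis of $\sH$. By what we have just shown, they define an $A$-linear quasi-isomorphism $\delta_{ab}\,\sH\otimes X\to C^*(\BB\sh a,\LL(X)\sh b)$. As each $\sH^i$ is finite dimensional, the theorem follows.
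\end{proof}

\subsection{} Finally, we show that the modules $\LL(X)$ account for all positive energy $V_k$-modules.

\begin{pro}\label{p:dec}
For $M\in\sP$ the following are equivalent.
\begin{enumerate}
\item $M\simeq\bigoplus_{a\geq0}\LL(X_a)\sh a$ for some $A$-modules $X_a$.
\item $M$ is a $V_k$-module.
\item The lowest component of every nonzero subquotient of $M$ is killed by $I$.
\end{enumerate}
\end{pro}

\begin{proof}
Only (3) $\Rightarrow$ (1) needs proof. We first show that (3) implies $\Ext^1_\sG(\BB\sh a,M)=0$. For fixed $a$, this holds by Lemma \ref{l:fin} when the lowest degree $b$ of $M$ is large. In general $M$ has a filtration with three subquotients, namely $\LL(M_b)\sh b$ and two modules in $\sP^{>b}$ satisfying (3). Since $\sH^1=0$, Theorem \ref{t:aff} and descending induction on $b$ give the vanishing.

So the functors $h_a=\Hom(\BB\sh a,-)$ are exact on short exact sequences of modules satisfying (3). They detect nonzero such modules, because $h_b(\LL(M_b)\sh b)=M_b$. The evaluation map
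\[
\bigoplus_a\LL(h_aM)\sh a\longrightarrow M
\]
becomes an isomorphism under every $h_a$, by Theorem \ref{t:aff}. Its source, kernel, image and cokernel satisfy (3). Hence the kernel and cokernel vanish.
\end{proof}

\section{Drinfeld--Sokolov reduction and the main theorem}\label{s:red}

Admissibility of the level is not used in this section until \ref{ss:end}.

\subsection{} We first define the version of the minus reduction that we need. The zero modes of $F$ in the Ramond sector generate $\sD\otimes Cl$. Let $\mathbb F$ be the free supercommutative algebra on the negative modes. Consider the right $\sD$-module $S=\C_\chi\otimes_{U(\fm)}U(\fn)$. For $M\in\sP$, put
\[
\mathscr C(M)=\bigoplus_n\Hom_\C(S,M_n)\otimes\Lambda^*\fn^*\otimes\mathbb F .
\]
By spectral flow along the Dynkin grading, this is a positive energy $V^k\otimes F$-module. The $n$th mode of $x\in\fg$ acts by $xt^n$, up to adding a scalar when $n=0$. The BRST differential preserves the energy grading, so the cohomology of $\mathscr C(M)$ lies in $\sP(\sW)$. It lies in $\sP(\bW)$ if $M$ is a $V_k$-module. We set
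\[
\Psi(M)=H^0(\mathscr C(M)).
\]

Let $X=M_0$. The energy zero part of $\mathscr C(M)$ is the Chevalley complex $\mathscr T$ of $\fn$ with coefficients in $\Hom_\C(S,X)$. This $\fn$-module is coinduced from the $\fm$-module $X\otimes\C_\chi$. So for Whittaker $X$, the cohomology of $\mathscr T$ is $\Wh(X)$ in degree zero. By (B2), $\Zhu(\sW)=Z$ acts on it in the standard way.

\subsection{}\label{ss:std} Let $R_j\in\sP(\sW)$ be the module freely generated by a vector of degree $j$, so that $\Hom(R_j,N)=N_j$. These modules are projective generators. The functor $N\mapsto N_0$ to $Z$-modules has a left adjoint $\mathbf M$ and a right adjoint $\mathbf N$, given by
\[
\mathbf M(E)=R_0\otimes_ZE,\qquad\mathbf N(E)_j=\Hom_Z((R_j)_0,E).
\]

Reordering a monomial in the modes of the $W^x$ produces only monomials of smaller total conformal weight. Hence $\mathbf M(E)$ is spanned by the ordered monomials in negative modes applied to $E$. Similarly, $(R_j)_0$ is spanned over $Z$ by the ordered monomials in positive modes applied to the generator.

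\begin{pro}\label{p:std}
For a Whittaker module $X$, the complexes $\mathscr C(\Ind X)$ and $\mathscr C(\Coind X)$ have cohomology only in degree zero, and the natural maps
\[
\mathbf M(\Wh X)\to\Psi(\Ind X),\qquad\Psi(\Coind X)\to\mathbf N(\Wh X)
\]
are isomorphisms. Moreover, each $(R_j)_0$ is a free $Z$-module.
\end{pro}

\begin{proof}
We claim that the cohomology of $\mathscr C=\mathscr C(\Ind X)$ is the direct sum of the copies of $H^*(\mathscr T)$ obtained by applying the ordered monomials in negative modes of the $W^x$. The argument follows the computation of $\sW$ itself in \cite{KW04}.

Let $\fc^\pm$ be the Lie superalgebra spanned by the negative modes of the generators of $C^\pm$. Filter $\mathscr C$ by the PBW filtration of $U(\fu)$. The negative modes of $J^x$ and $d\varphi_u$ have the same symbols as those of $x$ and $u$. So multiplication gives an isomorphism
\[
\mathscr C\simeq U(\fc^+)\otimes D,\qquad D=U(\fc^-)\mathscr T\simeq U(\fc^-)\otimes\mathscr T .
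\]
By (B1), $D$ is stable under the modes of $C^-$ and under $d$. Also $d$ makes $\fc^+$ an acyclic differential Lie superalgebra. Thus the above is a tensor product of complexes, and $D\to\mathscr C$ is a quasi-isomorphism.

Let $D_{\leq m}$ be spanned by the monomials in $\fc^-$ applied to $\mathscr T$ for which the conformal weights of the generators involved add up to at most $m$. All generators of $C^-$ have weight at least $\frac12$, and brackets lower the total weight by at least one. It follows by induction on $m$ that a nonnegative mode of a generator of weight $\Delta$ maps $D_{\leq m}$ into $D_{\leq m+\Delta-1/2}$.

Consequently $\gr D=\Sym(\fc^-)\otimes\mathscr T$. The symbol of a mode of an element of $C^-$ is found by discarding the terms with derivatives and keeping only the negative modes of each factor. The differential of $\gr D$ is therefore the sum of that of $\mathscr T$ and a derivation of $\Sym(\fc^-)$ that does not lower polynomial degree.

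Filter once more, by polynomial degree. By (B1), the linear part of the derivation is the Koszul differential of $\operatorname{ad}f$. The cohomology of the new associated graded complex is thus
\[
\Sym(t^{-1}\fg^f[t^{-1}])\otimes H^*(\mathscr T).
\]
A basis of it is given by the leading terms of the cocycles $W^{x_1}_{-n_1}\cdots W^{x_l}_{-n_l}\tau$, where the monomials are ordered and $\tau$ runs over representatives of a basis of $H^*(\mathscr T)$. Both filtrations are finite in each energy, so the claim follows. Together with the spanning property of $\mathbf M$, it proves the assertions about $\Ind X$.

The graded dual of $\mathscr C(\Coind X)$ is a right module for the modes, freely generated from $\mathscr T^*$ by the positive ones. The preceding argument applies to it with left and right, and positive and negative, exchanged. Dualizing back, we find that the ordered monomials of energy $j$ in the positive modes of the $W^x$ define a bijection
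\[
H^*(\mathscr C(\Coind X))_j\longrightarrow\textstyle\bigoplus\Wh(X),
\]
with one summand for each monomial. This bijection factors through $\mathbf N(\Wh X)_j$, which embeds in the target by the spanning property of $(R_j)_0$. So both maps in the factorization are bijective. As $\Wh X$ is an arbitrary $Z$-module, the monomials form a basis of $(R_j)_0$.
\end{proof}

\begin{cor}\label{c:exact}
For $M\in\sP_{\Wh}$, the complex $\mathscr C(M)$ has cohomology only in degree zero. The functor $\Psi:\sP_{\Wh}\to\sP(\sW)$ is exact and commutes with direct sums.
\end{cor}

\begin{proof}
Fix an energy $n$, and use descending induction on the lowest degree $b$ of $M$. The case $b>n$ is trivial. The first map in (D) gives the vanishing of the positive cohomology, and the second gives that of the negative cohomology. Exactness follows. The same induction, using the first map in (D), treats direct sums.
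\end{proof}

\subsection{} We deduce the analogues of \eqref{e:ic} and \eqref{e:high} for $\sW$.

\begin{lemma}\label{l:Wext}
Let $E$ be a projective $Z$-module and $E'$ any $Z$-module. Then $\Ext^*_\sW(\mathbf M(E)\sh a,N)=0$ for $N\in\sP(\sW)^{>a}$. Moreover, $\Ext^*_\sW(\mathbf M(E)\sh a,\mathbf N(E')\sh b)$ equals $\delta_{ab}\Hom_Z(E,E')$, placed in degree zero.
\end{lemma}

\begin{proof}
Put $Y=(R_j)_0$. We first show that $\mathbf M(Y)\to R_j$ is injective. Write $Y=\Wh(X)$, and choose a surjection $P\to\Coind X$ from a sum of modules $P_l(Q)$. The map $\Ind(P_0)\to P$ is injective, where here $P_0$ is the degree zero component. By Proposition \ref{p:std} and Corollary \ref{c:exact}, we obtain an injection and a surjection
\[
\mathbf M(\Psi(P)_0)\hookrightarrow\Psi(P)\twoheadrightarrow\mathbf N(Y).
\]
Lift the canonical map $R_j\to\mathbf N(Y)$ to $\Psi(P)$. In degree zero the lift makes $Y$ a direct summand of $\Psi(P)_0$. So the composition $\mathbf M(Y)\to R_j\to\Psi(P)$ is injective, as desired.

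The quotient of $R_j$ by the submodule generated in degree zero is $R_{j-1}\sh1$ for $j>0$. By induction, the kernel $K_a$ of $R_a\to\mathbf M(Z)\sh a$ has a finite filtration with subquotients $\mathbf M(Y_i)\sh i$, where $i<a$ and $Y_i$ is free.

We now argue by induction on $a$, and may take $E=Z$. For $N\in\sP(\sW)^{>a}$, both $\Ext^*(R_a,N)$ and $\Ext^*(K_a,N)$ vanish. This proves the first assertion, and also the second for $b>a$.

Let $b\leq a$. The value of $\Hom$ follows from adjunction. The groups $\Ext^{\geq2}$ vanish by the inductive hypothesis applied to $K_a$. An extension of $\mathbf M(Z)\sh a$ by $\mathbf N(E')\sh b$ lies in degrees $\geq b$, and its component of degree $b$ retracts onto $E'$. So it splits by adjunction.
\end{proof}

\begin{theo}\label{t:equiv}
The functor $\Psi:\sP_{\Wh}\to\sP(\sW)$ is an equivalence.
\end{theo}

\begin{proof}
We first show that $\Psi$ induces isomorphisms
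\begin{equation}\label{e:comp}
\Ext^*_{\sP_{\Wh}}(M,N)\longrightarrow\Ext^*_\sW(\Psi M,\Psi N).
\end{equation}
Let $M=\Ind(V\otimes Q)\sh a$, and note that $\Wh(V\otimes Q)$ is projective over $Z$. Compare Lemma \ref{l:Wext} with \eqref{e:ic} and \eqref{e:high}, using Lemma \ref{l:same}, Proposition \ref{p:std} and (W1). This shows that \eqref{e:comp} is an isomorphism if $N\in\sP^{>a}$, or if $N$ is a shift of a coinduced module. By (D) and descending induction, it is an isomorphism for all $N$. Passing to finite filtrations gives the case $M=P_j(Q)$. Passing to direct sums and projective resolutions gives the general case.

In particular $\Psi$ is fully faithful, and its essential image is closed under extensions, direct sums and cokernels. The image contains the shifts of the modules $\mathbf M(E)$. It therefore contains the generators $R_j$, by the filtration found in the proof of Lemma \ref{l:Wext}. So it is all of $\sP(\sW)$.
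\end{proof}

\subsection{}\label{ss:end} We now assemble the three steps.

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:equiv} and Lemma \ref{l:same}, there are isomorphisms
\[
\Ext^*_\sW(\Psi M,\Psi N)\simeq\Ext^*_\sG(M,N),\qquad M,N\in\sP_{\Wh},
\]
compatible with composition. We use them to transport the action of $\sH$.

Suppose that $\Psi(M)$ is a $\bW$-module, and let $X$ be the lowest component of a subquotient of $M$. Then $\Wh(X)$ is the lowest component of a subquotient of $\Psi(M)$, so it is a $\Zhu(\bW)$-module. By Section \ref{ss:brst}, $X$ is killed by $I$. Proposition \ref{p:dec} therefore applies to $M$.

Let $\mathscr A$ be the category of Whittaker $A$-modules, which is equivalent to the category of $\Zhu(\bW)$-modules. We have shown that the functor
\[
\prod_{a\geq0}\mathscr A\longrightarrow\sP(\bW),\qquad(X_a)\longmapsto\Psi\Big(\bigoplus_a\LL(X_a)\sh a\Big)
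\]
is essentially surjective. By the degree zero part of Theorem \ref{t:aff}, it is an equivalence.

The category $\mathscr A$ has the projective generator $Q/IQ$. By (W2) and (W1),
\[
\Ext^i_A(Q/IQ,X)=\Ext^i_\fg(Q,X)=0\qquad\text{for }i>0,\ X\in\mathscr A.
\]
So extensions in $\mathscr A$ agree with extensions of $A$-modules.

Now let $M,N\in\sP(\bW)$ correspond to $(Y_a)$ and $(X_a)$. The sum $\bigoplus_a\LL(X_a)\sh a$ is finite in each degree, so it is also a product in $\sG$. Theorem \ref{t:aff} gives
\[
\Ext^*_\sW(M,N)=\prod_a\sH\otimes\Ext^*_A(Y_a,X_a)=\sH\otimes\Ext^*_{\bW}(M,N).
\]
Here the product is taken in each cohomological degree, and we used that each $\sH^i$ is finite dimensional. This identification is the map of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For $f\in\mathbb O_q$, the algebra $\Zhu(\bW)$ is semisimple \cite[Section 4]{AvE}. By the equivalence just constructed, $\sP(\bW)$ is then a semisimple category whose simple objects have only scalar endomorphisms. Since $L$ and $L'$ are simple objects of $\sP(\bW)$, the corollary follows from Theorem \ref{t:main}.
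\end{proof}

\begin{thebibliography}{KW04}

\bibitem[A07]{A07} T. Arakawa, \emph{Representation theory of W-algebras}, Invent. Math. 169 (2007).
\bibitem[A11]{A11} T. Arakawa, \emph{Representation theory of W-algebras, II}, Adv. Stud. Pure Math. 61 (2011).
\bibitem[A14]{A14} T. Arakawa, \emph{Two-sided BGG resolutions of admissible representations}, Represent. Theory 18 (2014).
\bibitem[A15a]{A15a} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of W-algebras}, Int. Math. Res. Not. (2015).
\bibitem[A15b]{A15b} T. Arakawa, \emph{Rationality of W-algebras: principal nilpotent cases}, Ann. of Math. 182 (2015).
\bibitem[A16]{A16} T. Arakawa, \emph{Rationality of admissible affine vertex algebras in the category $\OO$}, Duke Math. J. 165 (2016).
\bibitem[AvE]{AvE} T. Arakawa and J. van Ekeren, \emph{Rationality and fusion rules of exceptional W-algebras}, J. Eur. Math. Soc. 25 (2023).
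\bibitem[Ark]{Ark} S. Arkhipov, \emph{Semi-infinite cohomology of associative algebras and bar duality}, Int. Math. Res. Not. (1997).
\bibitem[BG]{BG} J. Bernstein and S. Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).
\bibitem[BNW]{BNW} B. Boe, D. Nakano and E. Wiesner, \emph{Category $\OO$ for the Virasoro algebra: cohomology and Koszulity}, Pacific J. Math. 234 (2008).
\bibitem[Bo]{Bo} R. Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. 5 (1958).
\bibitem[DK]{DK} A. De Sole and V. Kac, \emph{Finite vs affine W-algebras}, with an appendix by A. D'Andrea, C. De Concini, A. De Sole, R. Heluani and V. Kac, Jpn. J. Math. 1 (2006).
\bibitem[Dh]{Dh} G. Dhillon, \emph{The Drinfeld--Sokolov reduction of admissible representations of affine Lie algebras}, arXiv:2109.12698.
\bibitem[DR]{DR} G. Dhillon and S. Raskin, \emph{Localization for affine W-algebras}, Adv. Math. 413 (2023).
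\bibitem[Fe]{Fe} B. Feigin, \emph{Conformal field theory and cohomologies of the Lie algebra of holomorphic vector fields on a complex curve}, Proc. ICM (Kyoto, 1990).
\bibitem[FF]{FF} B. Feigin and E. Frenkel, \emph{Quantization of the Drinfeld--Sokolov reduction}, Phys. Lett. B 246 (1990).
\bibitem[FFu]{FFu} B. Feigin and D. Fuchs, \emph{Cohomology of some nilpotent subalgebras of the Virasoro and Kac--Moody Lie algebras}, J. Geom. Phys. 5 (1988).
\bibitem[Fi]{Fi} P. Fiebig, \emph{The combinatorics of category $\OO$ over symmetrizable Kac--Moody algebras}, Transform. Groups 11 (2006).
\bibitem[FKW]{FKW} E. Frenkel, V. Kac and M. Wakimoto, \emph{Characters and fusion rules for W-algebras via quantized Drinfeld--Sokolov reduction}, Comm. Math. Phys. 147 (1992).
\bibitem[FT]{FT} E. Frenkel and C. Teleman, \emph{Self-extensions of Verma modules and differential forms on opers}, Compos. Math. 142 (2006).
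\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).
\bibitem[GF]{GF} I. Gelfand and D. Fuks, \emph{The cohomologies of the Lie algebra of the vector fields in a circle}, Funct. Anal. Appl. 2 (1968).
\bibitem[Gi]{Gi} V. Ginzburg, \emph{Harish-Chandra bimodules for quantized Slodowy slices}, Represent. Theory 13 (2009).
\bibitem[GK]{GK} M. Gorelik and V. Kac, \emph{On complete reducibility for infinite-dimensional Lie algebras}, Adv. Math. 226 (2011).
\bibitem[KRW]{KRW} V. Kac, S.-S. Roan and M. Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. 241 (2003).
\bibitem[KW89]{KW89} V. Kac and M. Wakimoto, \emph{Classification of modular invariant representations of affine algebras}, Adv. Ser. Math. Phys. 7 (1989).
\bibitem[KW04]{KW04} V. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. 185 (2004); corrigendum, 193 (2005).
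\bibitem[Ku]{Ku} S. Kumar, \emph{Rational homotopy theory of flag varieties associated to Kac--Moody groups}, Math. Sci. Res. Inst. Publ. 4 (1985).
\bibitem[Ma]{Ma} O. Mathieu, \emph{Classification of irreducible weight modules}, Ann. Inst. Fourier 50 (2000).
\bibitem[McR]{McR} R. McRae, \emph{On rationality for $C_2$-cofinite vertex operator algebras}, arXiv:2108.01898.
\bibitem[Ra]{Ra} S. Raskin, \emph{W-algebras and Whittaker categories}, Selecta Math. 27 (2021).
\bibitem[Sk]{Sk} S. Skryabin, appendix to A. Premet, \emph{Special transverse slices and their enveloping algebras}, Adv. Math. 170 (2002).
\bibitem[Te]{Te} C. Teleman, \emph{Lie algebra cohomology and the fusion rules}, Comm. Math. Phys. 173 (1995).

\end{thebibliography}
\end{document}
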